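\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem*{ques}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H}
\newcommand{\CH}{\mathbb{CH}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\sn}{\mathsf s}
\newcommand{\cs}{\mathsf c}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\dist}{dist}

\title{Almost nonpositive curvature without nonpositive curvature}
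\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study closed manifolds whose sectional curvature is bounded and almost nonpositive. Our main result is the construction, in every sufficiently large dimension, of a closed manifold $M$ which carries a nonpositively curved Riemannian metric of class $C^{1,1}$, but whose fundamental group is not that of any closed manifold with a nonpositively curved metric of class $C^2$. As a result, $M$ has smooth metrics with $-1\le K\le\epsilon$ for every $\epsilon>0$, with uniformly bounded diameter and with volume bounded below, and yet has no metric of continuous nonpositive curvature. The obstruction is that the fundamental group forces the curvature tensor to be discontinuous.
\end{abstract}

\maketitle

\section{Introduction}

The sign of the sectional curvature $K$ has strong consequences for the topology of a closed manifold. One would like to know which of them survive a small error in the sign, and whether allowing such an error produces any new manifolds. Fukaya and Yamaguchi \cite{FY}, confirming a conjecture of Gromov \cite{Gro}, proved that a closed $n$-manifold with diameter at most $D$ and $-1\le K\le \epsilon(n,D)$ is covered by $\R^n$. The lower curvature bound cannot be dropped, even for the $3$-sphere \cite{BG}. Such a manifold need not admit a metric with $K\le 0$, as nilmanifolds show, but these examples collapse. We address the question that remains when collapsing is excluded.

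\begin{ques}
Given $n$, $D$ and $v>0$, is there $\epsilon>0$ such that every closed Riemannian $n$-manifold with $-1\le K\le\epsilon$, diameter at most $D$ and volume at least $v$ admits a metric of nonpositive sectional curvature?
\end{ques}

This is a smoothing problem. By the Cheeger--Gromov compactness theorem, a sequence of such metrics with $\epsilon\to0$ subconverges to a $C^{1,\alpha}$ metric which is locally CAT(0) and has curvature bounded below in the sense of Alexandrov. Conversely, a metric with these bounds can be smoothed at the cost of an arbitrarily small error in the curvature \cite{BN}. The issue is whether the error can be removed, perhaps by passing to an entirely different metric.

Closed locally CAT(0) manifolds without nonpositively curved Riemannian metrics are known. Davis and Januszkiewicz \cite{DJ} detect them by the topology of the universal cover and its boundary. Davis, Januszkiewicz and Lafont \cite{DJL} use flats that are knotted at infinity. Stadler \cite{Sta} uses patterns of tori that force geodesics to branch, and his argument also excludes $C^2$ metrics. These obstructions reflect singular behavior of geodesics, which a lower curvature bound rules out. We know of no example in the literature with such a bound.

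Recall that a Riemannian metric is of class $C^{1,1}$ if its first derivatives are Lipschitz. Its curvature is then bounded and defined almost everywhere, and we call it \emph{nonpositively curved} if $K\le0$ almost everywhere. Our main result is that this class contains more manifolds than the classical one.

\begin{thmx}\label{thmA}
In every sufficiently large dimension there is a closed smooth manifold $M$ with the following properties:
\begin{enumerate}
\item $M$ carries a nonpositively curved Riemannian metric of class $C^{1,1}$, which in particular is locally CAT(0) with curvature bounded below, but
\item no closed manifold with a nonpositively curved Riemannian metric of class $C^2$ has fundamental group isomorphic to $\pi_1(M)$.
\end{enumerate}
\end{thmx}

Thus the only thing that fails is the continuity of the curvature tensor. As a corollary, we obtain a negative answer to the Question.

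\begin{corx}\label{corB}
Let $M$ be as in Theorem \ref{thmA}. There are $D,v>0$ such that, for every $\epsilon>0$, $M$ has a smooth metric with
\[
-1\le K\le\epsilon,\qquad \mathrm{diam}\le D,\qquad \mathrm{vol}\ge v.
\]
However, $M$ has no $C^2$ metric with $K\le0$. Along any sequence of such metrics with $\epsilon\to0$, the supremum of $|\nabla\Rm|$ tends to infinity.
\end{corx}

The proof of Theorem \ref{thmA} has a flexible half and a rigid half. Both involve a closed irreducible quotient $X$ of $\CH^2\times\CH^2$ and a finite group $F$, which we choose in Section \ref{sec:alg}. In Section \ref{sec:glue} we construct a nonpositively curved $C^{1,1}$ manifold $W$ with convex boundary, in which many totally geodesic copies of $X$ pass through one point and are permuted by $F$. In Section \ref{sec:close} we form a twisted product $(W\times T)/F$ with a flat torus $T$, and embed it in a closed manifold using Ontaneda's hyperbolization \cite{Ont}.

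The rigid half is in Section \ref{sec:obstruct}. In any nonpositively curved metric, the twisted product forces $F$ to act by isometries on the cross-section of the parallel set of $T$. A harmonic map forces a copy of $\CH^2$ through the fixed point. If the curvature is continuous at that point, then the symmetry makes two particular planes have the same curvature, while in $\CH^2$ their curvatures are $-1$ and $-4$.

\section{A finite group and an arithmetic lattice}\label{sec:alg}

In this section, we collect the algebraic ingredients. Throughout, $p$ is a large prime and $\zeta=e^{2\pi i/p}$.

\subsection{Almost orthogonal planes}

Let $H_p$ be the Heisenberg group of order $p^3$, and let $F=H_p\rtimes \mathrm{SL}_2(\mathbb F_p)$. The center $Z=\ip z$ of $H_p$ is central in $F$. For each $j\not\equiv0 \pmod p$, the group $H_p$ has a unique irreducible complex representation in which $z$ acts as $\zeta^j$. It has dimension $p$, and it extends to $F$ as the Weil representation \cite{Ger}. The computation in the next lemma is familiar from the theory of unitary designs \cite{GAE}.

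\begin{lem}\label{lem:weil}
Let $U$ be a unitary representation of $F$ in which $z$ acts as a scalar $\zeta^j\ne1$. Then $p$ divides $\dim_\C U$. If $\dim_\C U=p$, then:
\begin{itemize}
\item[(a)] $|\tr g|\le\sqrt p$ for all $g\in F\setminus Z$.
\item[(b)] Every $F$-invariant algebraic curvature tensor on the underlying real space of $U$ has the same sectional curvature on all complex lines.
\end{itemize}
\end{lem}

\begin{proof}
The first claim follows by restricting to $H_p$. If $\dim U=p$, then $\mathrm{End}(U)$ has a basis $T_a$, $a\in\mathbb F_p^2$, consisting of the images of coset representatives of $H_p/Z$. The $T_a$ are eigenvectors for conjugation by $H_p$, with distinct characters. An element $g\in F$ with image $s\in\mathrm{SL}_2(\mathbb F_p)$ sends $\C T_a$ to $\C T_{sa}$. The trace of $g$ on $\mathrm{End}(U)$ is $|\tr g|^2$, so this is at most the number of vectors fixed by $s$. That number is at most $p$ if $s\ne1$. Noncentral elements of $H_p$ have trace zero, and (a) follows.

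Since $\mathrm{SL}_2(\mathbb F_p)$ is transitive on nonzero vectors, $\mathrm{End}(U)$ is the sum of two distinct irreducible representations. Hence $|F|^{-1}\sum_g|\tr g|^4=2$. This is also the dimension of the commutant of $U\otimes U$, so $S^2U$ is irreducible. Write $I$ for the complex structure. The quartic polynomial $\Rm(u,Iu,Iu,u)$ is unchanged by $u\mapsto e^{i\theta}u$, so it is a Hermitian form on $S^2U$ evaluated at $u^2$. By Schur's lemma it is a multiple of $|u|^4$.
\end{proof}

Let $E'$ and $E''$ be the Weil representations in which $z$ acts as $\zeta$ and $\zeta^3$, and put $E=E'\oplus E''$. The real dimension of $E$ is $n=4p$. Given a complex $2$-plane $V'\subset E'$ and a coset $i=gZ\in F/Z$, write $V_i'=gV'$ and let $\pi_i$ be the orthogonal projection onto $V'_i$.

\begin{lem}\label{lem:orth}
Let $\mu>0$. If $p$ is large, there is a complex $2$-plane $V'\subset E'$ such that $\|\pi_i\pi_j\|\le\mu$ whenever $i\ne j$. The same holds in $E''$.
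\end{lem}

\begin{proof}
Let $e_1,e_2$ be a random orthonormal pair. Each of the six vectors $e_1$, $e_2$, $(e_1+\sqrt{-1}^{\,m}e_2)/\sqrt2$ is uniformly distributed on the unit sphere. For $g\notin Z$, the function $w\mapsto\ip{gw,w}$ on the sphere is $2$-Lipschitz, and its mean $\tr g/p$ has modulus at most $p^{-1/2}$. By L\'evy's concentration inequality \cite{MS}, its modulus exceeds $\mu/10$ with probability at most $Ce^{-cp\mu^2}$. As $|F|\le p^6$, some pair makes all of these quantities at most $\mu/10$. By polarization, the compression of each $g\notin Z$ to the span $V'$ of $e_1,e_2$ has norm at most $\mu$.
\end{proof}

The constant $\mu<1$ will be fixed in Lemma \ref{lem:plant}. We put $V_i=V_i'\oplus V_i''$. These are real $8$-planes of codimension $q=n-8$, and distinct ones meet only at the origin.

Choose an orthonormal basis $e_1,e_2$ of $V'$. Define a second complex structure $J$ on $V'$ by $J=I$ on $\C e_1$ and $J=-I$ on $\C e_2$, and do the same on $V''$. With respect to $J$, the element $z$ acts on $V'$ and $V''$ by
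\begin{equation}\label{eq:z}
\mathrm{diag}(\zeta,\zeta^{-1})\qquad\text{and}\qquad \mathrm{diag}(\zeta^3,\zeta^{-3}).
\end{equation}
Since $J$ commutes with $z$, it induces complex structures $J_i$ on $V'_i$ and $V_i''$.

\subsection{The lattice}

Choose $a\in\Z[\zeta+\zeta^{-1}]$ which is positive at the two real places given by $\zeta\mapsto\zeta$ and $\zeta\mapsto\zeta^3$, and negative at all the others. The special unitary group over $\Z[\zeta]$ of the form $|x_1|^2+|x_2|^2-a|x_3|^2$ is an irreducible cocompact lattice in $\mathrm{SU}(2,1)\times\mathrm{SU}(2,1)$; see \cite{WM}. It contains $\mathrm{diag}(\zeta,\zeta^{-1},1)$, which we identify with $z$. Let $\Gamma_0$ be a torsion-free normal subgroup of finite index, and set
\[
\Gamma=\Gamma_0\rtimes Z,\qquad \tilde X=\CH^2\times\CH^2,\qquad X=\Gamma_0\backslash\tilde X.
\]
By irreducibility, $\Gamma_0$ projects densely to each factor $\mathrm{SU}(2,1)$.

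We realize the two factors of $\tilde X$ as the unit balls of $(V',J)$ and $(V'',J)$, with curvature in $[-4,-1]$. Then $z$ acts by \eqref{eq:z} and fixes the origin $x_0$.

\section{Gluing locally symmetric spaces at a point}\label{sec:glue}

The goal of this section is the following:

\begin{prop}\label{prop:W}
For $p$ large, there is a compact $n$-manifold $W$ with an effective action of $F$ and an invariant nonpositively curved $C^{1,1}$ metric, such that:
\begin{enumerate}
\item the metric is smooth near $\partial W$, and $\partial W$ is strictly convex,
\item $W$ is obtained from a ball in $E$ by attaching, for each $i\in F/Z$, the product of a $q$-disc with the complement of a ball in $X$, and
\item $W$ deformation retracts onto a union of copies $X_i$ of $X$, joined at $x_0=0$. These are permuted by $F$, and $Z$ acts on each in the given way.
\end{enumerate}
\end{prop}

In Section \ref{subsec:plant} we build the metric near the point where the $X_i$ meet. At a small scale the $X_i$ look like the flats $V_i$, and in Section \ref{subsec:sep} we build a smooth metric that pulls these flats apart. We add the two metrics in Section \ref{subsec:add}, and attach the rest of the $X_i$ in Section \ref{subsec:attach}.

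We write $\delta$ for the Euclidean metric and $\Rm_g(u,v)=g(R(u,v)v,u)$. For constant vectors $u,v$ in a chart, we have $\Rm_g=\cL g+\cQ g$, where
\begin{equation}\label{eq:Rm}
\begin{split}
\cL g(u,v)&=\partial_u\partial_vg(u,v)-\tfrac12\partial_u^2g(v,v)-\tfrac12\partial_v^2g(u,u),\\
\cQ g(u,v)&=g^{-1}\big(\Gamma_g(u,v),\Gamma_g(u,v)\big)-g^{-1}\big(\Gamma_g(u,u),\Gamma_g(v,v)\big),
\end{split}
\end{equation}
and $2\Gamma_g(u,v)(w)=\partial_ug(v,w)+\partial_vg(u,w)-\partial_wg(u,v)$. Note that $\cL$ is linear and that $\cQ g$ depends only on the $1$-jet of $g$.

\subsection{A discontinuous curvature tensor}\label{subsec:plant}

On the unit ball of $E'$, let $\alpha_i=\ip{J_i\pi_ix,dx}$, where the inner product is real, and let
\[
g_i'=\frac{|dx|^2}{1-|x|^2}+\frac{\ip{x,dx}^2+\alpha_i^2}{(1-|x|^2)^2}.
\]
This smooth metric is invariant under the reflection in $V_i'$, and it restricts to the metric of $\CH^2$ on $V_i'$.

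\begin{lem}\label{lem:plant}
If $\mu$ is small enough, there is an $F$-invariant $C^{1,1}$ metric $g'$ near the origin of $E'$, smooth away from the origin, with $g'-\delta=O(|x|^2)$ and $\partial g'=O(|x|)$, which equals $g_i'$ on a conical neighborhood of $V_i'\setminus\{0\}$ for every $i$. Near the origin, $g'$ and the $g'_i$ have $K\le-\frac12$.
\end{lem}

\begin{proof}
Given $\tau>0$, there are $\eta>0$ and a smooth function $\beta$ with values in $[0,1]$ such that $\beta(s)=0$ for $s\le\eta$, $\beta(s)=1$ for $s\ge\frac12$, and $s|\beta'|+s^2|\beta''|\le\tau$. Put $\chi_i(x)=\beta(|\pi_ix|/|x|)$. Then $|\partial\chi_i|\le C\tau|\pi_ix|^{-1}$ and $|\partial^2\chi_i|\le C\tau|\pi_ix|^{-2}$, where $C$ denotes absolute constants. Define $g'$ by the formula for $g_i'$, with $\alpha_i^2$ replaced by $\sum_j\chi_j\alpha_j^2$. If $\mu<\eta$, then $g'=g_i'$ on a conical neighborhood of $V_i'\setminus\{0\}$.

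The part of $g'-\delta$ that is homogeneous of degree two is
\[
h=|x|^2|dx|^2+\ip{x,dx}^2+\textstyle\sum_j\chi_j\alpha_j^2,
\]
and $\Rm_{g'}=\cL h+O(|x|^2)$. Let $u,v$ be orthonormal. The first two terms of $h$ contribute $-1$ to $\cL h(u,v)$, and $\cL(\alpha_j^2)(u,v)=-3\ip{J_j\pi_ju,v}^2\le0$. This already gives the claim for $g_i'$. Since $|\alpha_j(u)|\le|\pi_jx||\pi_ju|$, the terms of $\cL(\chi_j\alpha_j^2)$ in which $\chi_j$ is differentiated are bounded by $C\tau(|\pi_ju|^2+|\pi_jv|^2)$. They vanish unless $|\pi_jx|\ge\eta|x|$.

The sum of any $m$ distinct projections $\pi_j$ has norm at most $1+(m-1)\mu$. Fix $m\ge2/\eta^2$ and suppose $\mu\le1/m$. Then fewer than $m$ indices satisfy $|\pi_jx|\ge\eta|x|$, and the sum of the corresponding projections has norm at most $2$. Hence $\cL h(u,v)\le-1+4C\tau$. We choose first $\tau$, with $4C\tau\le\frac14$, and then $\mu$.
\end{proof}

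We now fix $\mu$ and $p$, and define $g''$ and $g_i''$ on $E''$ in the same way.

\subsection{Separating transverse flats}\label{subsec:sep}

Let $(S,g_S)$ be the unit sphere of $E$, and let $r=|x|$. Choose $\theta<\pi/4$ so that the closed $2\theta$-neighborhoods of the spheres $S\cap V_i$ are disjoint. Let $U_i$ be the cone over the closed $\theta$-neighborhood of $S\cap V_i$. Points of this neighborhood have the form $\cs\,v+\sn\,w$, where $\cs=\cos\rho$, $\sn=\sin\rho$, $0\le\rho\le\theta$, and $v\in V_i$, $w\in V_i^\perp$ are unit vectors. There we define
\[
B_1=d\rho^2+\sn^2g_{S^{q-1}},\qquad B_2=\sn^2g_{S^7},
\]
so that $g_S=B_1+\cs^2g_{S^7}$. Extend $B_1$ and $B_2$ to smooth, $F$-invariant, nonnegative tensors on $S$ whose sum is positive definite off $\bigcup V_i$.

For a large parameter $\Lambda$, let $\varphi(r)=0$ for $r\le1$, and
\[
\varphi(r)=r^\Lambda\exp\Big(r-\frac{\Lambda}{r-1}\Big),\qquad
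\ell=\frac{\varphi'}{\varphi}=1+\frac\Lambda r+\frac{\Lambda}{(r-1)^2},\qquad \nu=\varphi\varphi'
\]
for $r>1$. One has $|\ell'|\le3\ell^2/\Lambda$. So for $\Lambda$ large,
\begin{equation}\label{eq:phi}
\ell\ge1,\qquad r\ell\ge\Lambda,\qquad \varphi\varphi''\ge\tfrac12\ell\nu,\qquad \varphi\ge r^{\Lambda/2}\ \text{ for }r\ge4 .
\end{equation}
Our model metric on $E$ is
\[
G=dr^2+r^2g_S+\varphi^2(B_1+r^2B_2).
\]
It is Euclidean on the unit ball, it induces the Euclidean metric on each $V_i$, and the spheres $\{r=\mathrm{const}\}$ are strictly convex.

The curvature of $G$ vanishes on planes tangent to $V_i$, so we need to measure the distance to such planes. Let $u,v$ be Euclidean orthonormal vectors at $x\ne 0$. For $x\in U_i$, put
\[
\omega=\sn^2+|u^\perp|^2+|v^\perp|^2,
\]
where $\perp$ denotes the component in $V_i^\perp$. Outside $\bigcup U_i$, put $\omega=1$.

\begin{prop}\label{prop:G}
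If $\Lambda$ is large, then for every $R'$ there is $c>0$ such that $\Rm_G(u,v)\le-c\,\nu\,\omega$ for $1<r\le R'$.
\end{prop}

\begin{proof}
\emph{Inside $U_i$.} Here $G$ is a warped product. The base is $dr^2+a^2g_{S^q}$, restricted to the cap $\rho\le\theta$, with $a=\sqrt{r^2+\varphi^2}$. The fiber is $S^7$, and the warping function is
\[
f=\sqrt{f_1^2+f_2^2},\qquad f_1=r\cs,\qquad f_2=r\varphi\sn .
\]
By \cite{BO}, the curvature operator is block diagonal. Its blocks are the curvature operator of the base, $-f^{-1}\Hess f\otimes\mathrm{id}$, and the scalar $-(|\nabla f|^2-1)/f^2$. We estimate them in turn.

The eigenvalues of the first block are $-a''/a$ and $-(a'^2-1)/a^2$. We have $aa'=r+\nu$, and so
\[
aa''\ge\varphi\varphi''\ge\nu/2,\qquad a^2(a'^2-1)\ge2r\nu-\varphi^2\ge\nu.
\]

For the second block, note that $f\Hess f\ge P:=f_1\Hess f_1+f_2\Hess f_2$. Use an orthonormal frame made of $\partial_r$, the $\rho$-direction, and the $w$-directions. The nonzero entries of the Hessian of a function $A(r)B(\rho)$ are
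\begin{align*}
rr&:\ A''B, & r\rho&:\ (A'-Aa'/a)B'/a,\\
\rho\rho&:\ AB''/a^2+A'Ba'/a, & ww&:\ AB'\cot\rho/a^2+A'Ba'/a.
\end{align*}
For $f_1$ these are $0$, $\sn(r\nu-\varphi^2)/a^3$, $\cs\nu/a^2$ and $\cs\nu/a^2$. For $f_2$, the $rr$ entry is at least $r\varphi''\sn$, the $r\rho$ entry is $\cs(\varphi^3+r^3\varphi')/a^3$, and the other two are nonnegative. Therefore
\[
P_{rr}\ge\tfrac12r^2\ell\nu\sn^2,\qquad P_{\rho\rho},P_{ww}\ge\frac{r\nu\cs^2}{a^2},\qquad |P_{r\rho}|\le\frac{r\sn\cs(2r^3\nu+\varphi^4)}{a^3},
\]
and for $\rho>0$,
\[
\frac{P_{r\rho}^2}{P_{rr}P_{\rho\rho}}\le\frac{16r^5}{\ell a^4}+\frac4{r\ell^3}.
\]
By \eqref{eq:phi}, the right side is at most $260/\Lambda$ for $r\le4$, and at most $16r^{5-2\Lambda}+4/\Lambda$ for $r\ge4$. So for $\Lambda$ large, $P$ is at least half of its diagonal part.

For the third block, put $y=\varphi^2\sn^2$. Then
\[
(\partial_rf)^2=\frac{(\cs^2+y+r\ell y)^2}{\cs^2+y}\ge\cs^2+2r\ell y=1+\sn^2(2r\nu-1).
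\]
If $r\nu\ge1$, this gives $|\nabla f|^2-1\ge r\nu\sn^2$. If $r\nu\le1$, then $\varphi^2\le1/\Lambda$, and
\[
\frac{(\partial_\rho f)^2}{a^2}=\frac{\sn^2(1-\varphi^2)^2}{(1+\varphi^2\tan^2\rho)(1+\varphi^2/r^2)}\ge\sn^2(1-4\varphi^2).
\]
Again $|\nabla f|^2-1\ge\sn^2(2r\nu-4\varphi^2)\ge r\nu\sn^2$.

Thus for $r\le R'$ the curvature operator is at most $-c\nu(\sn^2+\Pi)$, where $\Pi$ is the projection onto the bivectors that involve a direction tangent to the cap. The span of $\partial_r$ and the fiber is within $O(\sn)$ of $V_i$, and the estimate follows.

\emph{Outside $\bigcup U_i$.} Write $G=dr^2+g_r$ and $B=B_1+r^2B_2$. In this part of the proof the constants do not depend on $\Lambda$, and $B\ge c\,g_S$. The second fundamental form of the spheres is
\[
\mathrm{II}=rg_S+\nu B+r\varphi^2B_2=r^{-1}g_r+(\ell-r^{-1})\varphi^2B+r\varphi^2B_2.
\]
The metric $g_r$ has the form $\sum\psi_j(r)^2T_j$, with fixed tensors $T_j\ge0$ and $\psi_j=r,\varphi,r\varphi$. By Cauchy--Schwarz, the shape operator $\mathcal S$ satisfies $|\mathcal Su|^2\le\sum\psi_j'^2T_j(u,u)$. Hence, for $u$ tangent to the sphere,
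\[
-\Rm_G(u,\partial_r)=\tfrac12\partial_r^2g_r(u,u)-|\mathcal Su|^2\ge\textstyle\sum\psi_j\psi_j''T_j(u,u)\ge\frac12\ell\nu B(u,u).
\]
Every plane has an orthonormal basis $u$, $\cos\alpha\,v+\sin\alpha\,\partial_r$ with $u,v$ tangent to the sphere. By the Codazzi equation, its curvature is at most
\begin{equation}\label{eq:plane}
\cos^2\alpha\,K(u,v)+\sin^2\alpha\,K(u,\partial_r)+4|\sin\alpha\cos\alpha|\,|\nabla\mathrm{II}|.
\end{equation}

Suppose $r\le4$, so that $\ell\ge\Lambda/4$, and put $\kappa=\varphi^2/(r^2+\varphi^2)$. Then $g_r=(r^2+\varphi^2)((1-\kappa)g_S+\kappa B)$, and the second factor ranges over a compact family of metrics. It follows that $g_r$ has curvature at most $r^{-2}+C\kappa$, that $\mathcal S\ge r^{-1}+c\ell\kappa$, and that $|\nabla\mathrm{II}|\le C\ell\kappa$. For $\Lambda$ large, the Gauss equation gives $K(u,v)\le-c\ell\kappa$, while $K(u,\partial_r)\le-c\ell^2\kappa$. The product of these two bounds is of order $\ell^3\kappa^2$, which is much larger than $|\nabla\mathrm{II}|^2$. So \eqref{eq:plane} is at most $-c\ell\kappa=-c\nu/a^2$.

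Suppose $r\ge4$. For $\Lambda$ large we have $\varphi^2B\ge g_r/2$, so $\mathcal S\ge\ell/2$ and $K(u,\partial_r)\le-\ell^2/4$. The metric $\varphi^{-2}g_r$ is at least $c\,g_S$ and has $C^2$ norm at most $Cr^2$. Thus, for a fixed exponent $N$, the curvature of $g_r$ is $O(r^N\varphi^{-2})$ and $|\nabla\mathrm{II}|=O(\ell r^N\varphi^{-1})$. By \eqref{eq:phi}, $r^N\varphi^{-1}\to0$ uniformly as $\Lambda\to\infty$. So \eqref{eq:plane} is at most $-\ell^2/8$. This completes the proof.
\end{proof}

We fix such a value of $\Lambda$.

\subsection{Some curvature estimates}\label{subsec:add}

We now add to $G$ a rescaled copy of $g'\oplus g''$. For small $\epsilon>0$, define matrix-valued functions on bounded subsets of $E$ by
\[
k^0(x)=(g'\oplus g'')(\epsilon x)-\delta,\qquad k^i(x)=(g'_i\oplus g''_i)(\epsilon x)-\delta .
\]
Then $k^0=O(\epsilon^2)$ in $C^{1,1}$, and $k^i=O(\epsilon^2)$ in $C^\infty$. Write $u=u'+u''$ according to the splitting $E=E'\oplus E''$. Both $\delta+k^0$ and $\delta+k^i$ satisfy
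\begin{equation}\label{eq:margin}
\Rm(u,v)\le-c\epsilon^2\mathcal A^2,\qquad \mathcal A=|u'\wedge v'|+|u''\wedge v''|.
\end{equation}
The difference $j=k^0-k^i$ is the sum of a tensor on $E'$ and a tensor on $E''$. These vanish on conical neighborhoods of $V_i'\setminus\{0\}$ and $V_i''\setminus\{0\}$, respectively. With $d=\dist(x,V_i)$, we therefore have
\begin{equation}\label{eq:j}
|j|\le C\epsilon^2d^2,\qquad|\partial j|\le C\epsilon^2d.
\end{equation}

Let $\chi(r)$ be a cutoff equal to $1$ for $r\le2$ and to $0$ for $r\ge3$. Let $\eta_i$ be a cutoff in the angle to $V_i$, the same for every $i$, equal to $1$ on $U_i$ and to $0$ beyond the angle $2\theta$. Set
\[
k=\chi k^0+(1-\chi)\textstyle\sum_i\eta_ik^i .
\]
This tensor is $F$-invariant, it is smooth for $r\ge3$, and it equals $k^i+\chi j$ on $U_i$.

\begin{prop}\label{prop:sum}
Given $R'>3$, the metric $G+k$ is nonpositively curved on $\{r\le R'\}$ for all sufficiently small $\epsilon$.
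\end{prop}

\begin{proof}
For $r\le1$ the metric is $\delta+k^0$, so suppose $1<r\le R'$. Constants may depend on $R'$ but not on $\epsilon$. We will show that
\begin{align}
&\Rm_{\delta+k}\le0\ \text{ for }r\le2,\qquad \Rm_{\delta+k}\le C\epsilon^2\omega\ \text{ for }r\ge2,\label{eq:one}\\
&\Delta:=\Rm_{G+k}-\Rm_G-\Rm_{\delta+k}\quad\text{satisfies}\quad|\Delta|\le C\epsilon^2\nu\omega.\label{eq:two}
\end{align}
Since $\nu$ is bounded away from zero on $[2,R']$, the result then follows from Proposition \ref{prop:G}.

\emph{Proof of \eqref{eq:one}.} The claim is clear for $r\le2$, and also outside $\bigcup U_i$, where $\omega=1$. On $U_i$, put $g=\delta+k^i$. As $\cQ$ is a smooth function of the $1$-jet,
\[
\cQ(g+\chi j)-(1-\chi)\cQ g-\chi\cQ(g+j)=O(|j|+|\partial j|^2).
\]
Also, up to an error $O(|j|)$, the difference $\cL(\chi j)-\chi\cL j$ equals
\[
-\partial_u\chi\,\big(\partial_uj(v,v)-\partial_vj(u,v)\big)-\partial_v\chi\,\big(\partial_vj(u,u)-\partial_uj(v,u)\big).
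\]
The expression $\partial_uj(v,w)-\partial_vj(u,w)$ is alternating in $u,v$, and it is the sum of a term depending on $u',v'$ and a term depending on $u'',v''$. So it is $O(|\partial j|\mathcal A)$. By \eqref{eq:margin} and \eqref{eq:j},
\[
\Rm_{g+\chi j}\le-c\epsilon^2\mathcal A^2+C\epsilon^2d\,\mathcal A+C\epsilon^2d^2\le C\epsilon^2d^2\le C\epsilon^2\omega .
\]

\emph{Proof of \eqref{eq:two}.} Since $\cL$ is linear, $\Delta=\cQ(G+k)-\cQ G-\cQ(\delta+k)$. This is a smooth function of the $1$-jets of $G-\delta$ and of $k$, and it vanishes when either jet does. Write $G-\delta=\varphi^2H$, where $H=B_1+r^2B_2$. The $1$-jet of this tensor is
\[
\big(b_1H,\ b_1\partial H+b_2\,dr\otimes H\big),\qquad b=(b_1,b_2)=(\varphi^2,2\nu),
\]
and $|b|\le3\nu$. Hence $|\Delta|\le C\epsilon^2\nu$, which suffices outside $\bigcup U_i$.

On $U_i$, we treat $b$ and the $1$-jet $(j_0,j_1)$ of $\chi j$ as independent parameters, and write $\Delta=\Delta(x,u,v;b,j_0,j_1)$. Consider a point where $x,u,v$ all lie in $V_i$ and $j_0=j_1=0$. The tensors $H$ and $k^i$ are invariant under the reflection in $V_i$, and $H(u,\cdot)=0$ along $V_i$ for every $u\in V_i$. It follows that:
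\begin{itemize}
\item for every $b$, the jet above contributes nothing to the Christoffel covectors of pairs of vectors in $V_i$,
\item the corresponding covectors of $k^i$ vanish on $V_i^\perp$, and
\item $G+k^i$ and $\delta+k^i$ are block diagonal for $V_i\oplus V_i^\perp$, with the same first block.
\end{itemize}
By \eqref{eq:Rm}, both $\Delta$ and $\partial\Delta/\partial j_1$ vanish at such a point.

The function $\Delta(\,\cdot\,;b,0,0)$ is even in $(x^\perp,u^\perp,v^\perp)$, and it is $O(\epsilon^2|b|)$ in $C^2$. By Taylor's theorem it is $O(\epsilon^2\nu\omega)$. Since $\Delta$ vanishes for $b=0$, its derivatives in the remaining variables are $O(|b|)$. Another application of Taylor's theorem, together with \eqref{eq:j}, gives
\[
|\Delta(\,\cdot\,;b,j_0,j_1)-\Delta(\,\cdot\,;b,0,0)|\le C\nu\big(|j_0|+\sqrt\omega\,|j_1|+|j_1|^2\big)\le C\epsilon^2\nu\omega. \qedhere
\]
\end{proof}

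\subsection{Attaching the locally symmetric spaces}\label{subsec:attach}

For a Riemannian manifold $N$, let $\cT(N)$ be the product $\Hy^q\times N$ with the metric $g_{\Hy^q}+\cosh^2\!\varrho\;g_N$. Here $\varrho$ is the distance to the origin in $\Hy^q$, and we use normal coordinates $\xi\in\R^q$ on $\Hy^q$. The curvature operator is $-1$ on bivectors involving a direction of $\Hy^q$. On a plane tangent to $N$, the curvature is $(K_N-\sinh^2\varrho)/\cosh^2\varrho$. So if $N$ is nonpositively curved, then so is $\cT(N)$. The tubes $\{\varrho\le\mathrm{const}\}$ are strictly convex.

\begin{proof}[Proof of Proposition \ref{prop:W}]
For large $R$, introduce coordinates on $U_i$ consisting of $t=r-R$, $y=\varphi(R)\rho w\in\R^q$, and local normal coordinates $\mathsf v$ on the sphere of radius $R$ in $V_i$. Since $\varphi(R+t)/\varphi(R)\to e^t$ as $R\to\infty$, the metric $G$ converges smoothly on compact sets to
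\[
G_\infty=dt^2+e^{2t}|dy|^2+(1+e^{2t}|y|^2)|d\mathsf v|^2 .
\]
The first two terms form the upper half-space $\Hy^{q+1}$, with height $e^{-t}$. The distance $\varrho$ to the axis $\{y=0\}$ satisfies $\sinh\varrho=e^t|y|$. In Fermi coordinates $(\sigma,\xi)$ about this axis, where $\sigma=t-\log\cosh\varrho$, we have
\[
G_\infty=g_{\Hy^q}+\cosh^2\!\varrho\,(d\sigma^2+|d\mathsf v|^2).
\]
That is, the limit is $\cT(\R^8)$.

Choose a smooth nondecreasing function $\psi\colon[0,\infty)\to[0,1]$, equal to $\lambda s$ for small $s$ and to $1$ for large $s$, with $\psi\psi''>-1$. Any sufficiently slow reparametrization of a fixed such profile will do. The region $\{e^{-t}\ge\psi(|y|)\}$ has strictly convex boundary for $G_\infty$. In the $\Hy^{q+1}$ directions this is because $|y|^2+\psi(|y|)^2$ has positive definite Hessian. In the $\mathsf v$ directions it is because $\varrho$ has positive outward derivative. For large $|y|$ the boundary is $\{t=0\}$. For some $L$, the part of the region where $\sigma\ge L$ is the tube $\{\sinh\varrho\le1/\lambda\}$.

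Let $\Omega\subset E$ be the union of the ball $\{r\le R\}$ and, in each $U_i$, the set where $t\ge0$, $e^{-t}\ge\psi(|y|)$ and $\sigma\le L+1$. For $R$ large, the boundary of $\Omega$ is strictly convex for $G$, apart from the ends $\{\sigma=L+1\}$. Once $R$ is fixed, the same is true for $G+k$ when $\epsilon$ is small, and $G+k$ is nonpositively curved on $\Omega$ by Proposition \ref{prop:sum}.

Let $X_\epsilon$ be $X$ with distances multiplied by $1/\epsilon$. For small $\epsilon$, the map $x\mapsto\epsilon x$ identifies the ball of radius $R+L+1$ in $V_i$, with the metric induced by $G+k$, isometrically and $Z$-equivariantly with a neighborhood of $x_0$ in $X_\epsilon$. We let $Z$ act on $\Hy^q$ through its action on $V_i^\perp$. Take the tube $\{\sinh\varrho\le1/\lambda\}$ in $\cT(X_\epsilon)$, and remove the part lying over the ball of radius $R+L$. Glue what is left to the piece $\{L\le\sigma\le L+1\}$ of $\Omega\cap U_i$ by
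\[
(\sigma,\xi,v)\longmapsto(\xi,(R+\sigma)v),\qquad v\in S\cap V_i.
\]
Doing this $F$-equivariantly for all $i$ produces a manifold $W$ with properties (2) and (3).

On each overlap we have two smooth metrics. Both are invariant under $\xi\mapsto-\xi$, and both induce the metric of $X_\epsilon$ on $\{\xi=0\}$. Both converge smoothly to $G_\infty$ if we let first $\epsilon\to0$ and then $R\to\infty$. Interpolate between them with a fixed cutoff in $\sigma$. The resulting metric $\hat g$ has the same three properties, so the boundary stays strictly convex.

It remains to check the curvature of $\hat g$. Let $\omega_\infty$ be the sum of $|\xi|^2$ and the squares of the $\xi$-components of an orthonormal pair $u,v$. On the overlap, $\Rm_{G_\infty}\le-c\,\omega_\infty$. The function $\Rm_{\hat g}-\Rm_{G_\infty}$ is even in $\xi$ and these components, and it tends to zero in $C^2$. Where they all vanish it equals the curvature of the totally geodesic submanifold $X_\epsilon$, so it is nonpositive there. By Taylor's theorem,
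\[
\Rm_{\hat g}\le-c\,\omega_\infty+o(1)\,\omega_\infty\le0
\]
when $R$ is large and $\epsilon$ is small.
\end{proof}

\section{From a twisted product to a closed manifold}\label{sec:close}

In this section, we construct the manifold $M$. We begin with a standard smoothing statement.

\begin{lem}\label{lem:smooth}
On compact sets, a nonpositively curved $C^{1,1}$ metric $g$ is a $C^1$ limit of smooth metrics with $-C\le K\le\epsilon_m$, where $\epsilon_m\to0$. In particular, $g$ is locally CAT(0), with curvature locally bounded below.
\end{lem}

\begin{proof}
Mollify $g$ in a chart. The mollified metrics converge in $C^1$ and are bounded in $C^2$. The operator $\cL$ commutes with mollification, $\cL g\le-\cQ g$ almost everywhere, and $\cQ g$ is continuous. So the mollified metrics satisfy $\Rm\le o(1)$. Now patch them with a partition of unity $\{\vartheta_a\}$. Because of the $C^1$ convergence, $\Rm_{\sum\vartheta_ag_a}=\sum\vartheta_a\Rm_{g_a}+o(1)$. The injectivity radii are locally bounded below, so triangle comparison holds on balls of uniform size and passes to the limit.
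\end{proof}

Every finite group acts freely and isometrically on some flat torus \cite{AK}. Let $T$ be such a torus for $F$, of dimension $b$. By multiplying with circles, we may take $b$ to be any sufficiently large integer. Set
\[
W'=(W\times T)/F .
\]
This is a compact nonpositively curved manifold of dimension $n+b$ with convex boundary.

The group $\Pi=\pi_1(W')$ has a normal subgroup $A=\pi_1(T)\cong\Z^b$, and $\Pi/A$ is the group of all lifts of elements of $F$ to $\tilde W$. By Proposition \ref{prop:W}(3), the group $\Pi/A$ contains $F$, as the stabilizer of a lift of $0$. It also contains $\Gamma$, as the stabilizer of a copy of $\tilde X$ through that point, and these two subgroups share the element $z$. The preimage $\hat\Gamma\subset\Pi$ of $\Gamma$ is the fundamental group of the closed manifold $(X\times T)/Z$. It contains $\Gamma_0\times A$ with finite index.

To close up $W'$, we use the relative form of Riemannian hyperbolization.

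\begin{thm}[Ontaneda]\label{thm:ont}
Let $B$ be a closed connected smooth manifold of dimension at least $5$ which bounds a compact manifold and has $\mathrm{Wh}(\pi_1B)=0$. Let $h$ be a Riemannian metric on $B$. For arbitrarily large $r_0$, there is a compact negatively curved Riemannian manifold $Q$ with boundary $B$ in which a collar of the boundary is isometric to $[r_0,r_0+1)\times B$ with the metric $dr^2+e^{2r}h$.
\end{thm}

This is the construction carried out in the proof of Theorem A of \cite[Section 11]{Ont}. One cones off the boundary of a null-cobordism, hyperbolizes and smooths, and removes a ball around the cone point. Almost flatness of $B$ is used there only to fill in a cusp; see \cite{Bel} for an account with general $B$. It makes no difference whether the warping function is $e^r$ or a multiple of $\sinh r$, since for large $r$ one can pass between them by a cutoff.

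\begin{prop}\label{prop:M}
There is a closed $(n+b)$-manifold $M$ with a nonpositively curved $C^{1,1}$ metric such that $\pi_1(M)$ contains $\Pi$.
\end{prop}

\begin{proof}
Let $B=\partial W'$. On a collar $[-t_0,0]\times B$, the metric is smooth and has the form $dt^2+g_t$, with $\Hess t\ge0$. Let $\psi(t)$ be smooth and concave, equal to $1$ near $-t_0$ and to $-ct$ near $0$, with $c>0$. If we multiply the metric by $\psi^{-2}$, the curvature of a plane $P$ becomes
\[
\psi^2K(P)+\psi\tr_P\Hess\psi-|\nabla\psi|^2\le0 .
\]
After a constant rescaling, and with $r=-\log(-t)$, the new metric is $dr^2+e^{2r}g_t$ for large $r$. Here $g_t\to g_0$ exponentially fast in $r$, with all derivatives. Cutting off $g_t-g_0$ at a large value of $r$ keeps the curvature there close to $-1$. We obtain a nonpositively curved metric on the interior of $W'$ that equals $dr^2+e^{2r}g_0$ for large $r$.

By Proposition \ref{prop:W}(2), $W$ has a handle decomposition with handles of index at most $8\le n-3$. Hence $B$ is connected and $\pi_1(B)=\Pi$. By Lemma \ref{lem:smooth}, $\Pi$ is the fundamental group of a compact locally CAT(0) manifold with boundary. So $\mathrm{Wh}(\Pi)=0$, by the theorem of Bartels and L\"uck for torsion-free CAT(0) groups \cite{BL}.

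Apply Theorem \ref{thm:ont} with $h=g_0$, and replace $\{r\ge r_0\}$ by $Q$. The result is the closed manifold $M$. It is locally CAT(0), and the complement of the collar in $W'$ is a locally convex subset. This subset is therefore $\pi_1$-injective \cite[II.4.14]{BH}.
\end{proof}

\section{The obstruction to continuous curvature}\label{sec:obstruct}

We now show that the subgroup $\Pi$ is incompatible with a $C^2$ metric in this dimension.

\begin{thm}\label{thm:obstruct}
Let $M'$ be a closed $(n+b)$-manifold with a nonpositively curved $C^2$ metric. Then $\pi_1(M')$ has no subgroup isomorphic to $\Pi$.
\end{thm}

Suppose otherwise. By the flat torus theorem \cite[II.7.1]{BH}, the union of the flats in $\tilde M'$ on which $A$ acts as a lattice of translations is a closed convex set
\[
\Min(A)=Y\times\R^b .
\]
The group $\Pi$ preserves this splitting, and $A$ acts trivially on $Y$. So $\Pi/A$ acts properly by isometries on the complete CAT(0) space $Y$. In Section \ref{subsec:harm} we map $\tilde X$ to $Y$, and in Section \ref{subsec:fixed} we study this map at a fixed point of $F$.

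\subsection{A harmonic map}\label{subsec:harm}

The next lemma uses the Bochner formula for locally reducible domains, as in the work on geometric superrigidity of Mok--Siu--Yeung \cite{MSY} and Jost--Yau \cite{JY}. Let $T_1$ and $T_2$ be the tangent distributions of the two factors of $\tilde X$.

\begin{lem}\label{lem:harm}
For some $w_0\in\R^b$, there is a $C^2$ map $f\colon\tilde X\to\tilde M'$ with image in $Y\times\{w_0\}$, which is $\Gamma$-equivariant as a map to $Y$. On each of $T_1$ and $T_2$, the pullback metric is a positive constant multiple of the given metric.
\end{lem}

\begin{proof}
By \cite{KS}, there is a Lipschitz energy-minimizing map $(X\times T)/Z\to M'$ in the homotopy class determined by $\hat\Gamma\subset\pi_1(M')$. Let $\Phi\colon\tilde X\times\R^b\to\tilde M'$ be its equivariant lift. The projection onto $\Min(A)$ is equivariant and $1$-Lipschitz, so we may assume that $\Phi$ takes values in $\Min(A)$. The Christoffel symbols of $M'$ are $C^1$, so elliptic regularity gives $\Phi\in C^2\cap W^{3,2}_{\mathrm{loc}}$.

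Split the tangent bundle of $X\times T$ orthogonally into $T_1$, $T_2$ and $b$ parallel line fields $T_3,\dots,T_{b+2}$. Let $\tau_a$ be the trace of $\nabla d\Phi$ over $T_a$. For $a\ne a'$, integrating by parts twice gives
\[
\int\ip{\tau_a,\tau_{a'}}=\int\sum_{e,e'}\Big(|\nabla d\Phi(e,e')|^2-\Rm\big(d\Phi(e),d\Phi(e')\big)\Big)\ge0,
\]
where $e$ and $e'$ run over orthonormal bases of $T_a$ and $T_{a'}$. The curvature of the domain does not appear, because it vanishes on mixed pairs. Since $\sum\tau_a=0$, it follows that every $\tau_a$ vanishes, and that $\nabla d\Phi(T_a,T_{a'})=0$ for $a\ne a'$.

In particular, $\nabla d\Phi(w,\cdot)=0$ for every $w$ tangent to $\R^b$. So $\Phi(x,\cdot)$ sends lines to geodesics. Its $Y$-component is periodic, hence constant. Its $\R^b$-component is affine and $A$-equivariant, hence invertible. Thus the vectors $d\Phi(w)$ span the tangent space of a flat $\{y\}\times\R^b$.

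For $e,e'\in T_1$ and constant $w$, the quantities $\ip{d\Phi(e),d\Phi(e')}$ and $\ip{d\Phi(e),d\Phi(w)}$ are parallel along all factors but the first. So they define a continuous symmetric form and a continuous $1$-form on $\CH^2$. These are invariant under the dense projection of $\Gamma_0$, and therefore under $\mathrm{SU}(2,1)$. The symmetric form is then a constant multiple of the metric, and the $1$-form is zero. The same holds for $T_2$. Hence $f=\Phi(\cdot,0)$ has constant $\R^b$-component, and it is $\Gamma$-equivariant as a map to $Y$.

If one of the two constants were zero, $f$ would factor through the other copy of $\CH^2$. Infinitely many elements of $\Gamma_0$ move a given point of that copy by at most $1$. This contradicts the properness of the action on $Y$.
\end{proof}

\subsection{The curvature at a fixed point}\label{subsec:fixed}

Identify $Y$ with $Y\times\{w_0\}$. The finite group $F$ fixes a point $y_0\in Y$. Let $\log\colon\tilde M'\to T_{y_0}\tilde M'$ be the inverse of the exponential map, which is a $C^1$ diffeomorphism, and let $L$ be the linear span of $\log(Y)$. It is orthogonal to the flat through $y_0$, so $\dim L\le n$. Isometries of $Y$ preserve lengths and angles. Hence $F$ acts orthogonally on $L$, and $\log|_Y$ is equivariant.

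\begin{lem}\label{lem:fixed}
We have $L=L'\oplus L''$, where $L'$ and $L''$ are complex representations of $F$ of dimension $p$ on which $z$ acts as $\zeta$ and $\zeta^3$. Moreover, $f(x_0)=y_0$, and the restriction to $L$ of the curvature tensor at $y_0$ is $F$-invariant.
\end{lem}

\begin{proof}
The map $\log\circ f\colon\tilde X\to L$ is $C^1$ and commutes with $z$. Its derivative at $x_0$ is injective on $T_1$ and on $T_2$. By \eqref{eq:z}, both $\zeta$ and $\zeta^3$ are eigenvalues of $z$ on $L\otimes\C$. Since $z$ is central, the corresponding real subspaces $L'$ and $L''$ are complex representations of $F$. By Lemma \ref{lem:weil}, each has real dimension at least $2p$. As $\dim L\le4p$, equality holds throughout, and $L=L'\oplus L''$ is the whole orthogonal complement of the flat. In particular, $z$ fixes no nonzero vector of $L$, so $\log f(x_0)=0$.

We claim that $y_0$ is an interior point of $\Min(A)$. If not, convexity gives a unit vector $\mathbf n$ at $y_0$ with $\ip{\mathbf n,\log m}\le0$ for all $m\in\Min(A)$. This vector is orthogonal to the flat, so it lies in $L$. For $y\in Y$ we have $\sum_{s=0}^{p-1}\log(z^sy)=0$, and hence $\ip{\mathbf n,\log y}=0$. This is impossible, because $\log(Y)$ spans $L$. So $\log(Y)$ contains a neighborhood of the origin in $L$.

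We now use that the curvature is continuous. The Jacobi equation shows that, in normal coordinates, the squared norm of a vector $u$ at $x$ is $|u|^2-\frac13\Rm(x,u)+o(|x|^2|u|^2)$. It follows that
\[
\dist(\exp tu,\exp tv)^2=t^2|u-v|^2-\tfrac13t^4\Rm(u,v)+o(t^4).
\]
For $u,v\in L$ and small $t$, the left side is $F$-invariant. Therefore so is $\Rm(u,v)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obstruct}]
Restrict $f$ to the first factor $\CH^2$ through $x_0$. This is a $C^2$ homothetic immersion. For $v\in T_1$ at $x_0$,
\[
\log f(\exp tv)=t\,df(v)+\tfrac12t^2\,\nabla df(v,v)+o(t^2).
\]
So its second fundamental form at $x_0$ is a $z$-equivariant linear map $S^2T_1\to L$. The eigenvalues of $z$ on $S^2T_1$ are $1$ and $\zeta^{\pm2}$, while those on $L$ are $\zeta^{\pm1}$ and $\zeta^{\pm3}$. Hence the second fundamental form vanishes at $x_0$.

The Gauss equation holds for a $C^2$ immersion in the sense of distributions, by approximation. Here both of its sides are continuous, so it holds at $x_0$. We conclude that $df$ multiplies the sectional curvatures of all planes in $T_1$ at $x_0$ by one positive constant.

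At $x_0$ we have $T_1=V'$. Since $df$ commutes with $z$, it maps $V'$ into $L'$ and is complex linear for $I$. By Lemmas \ref{lem:weil}(b) and \ref{lem:fixed}, all $I$-complex lines of $V'$ must then have the same curvature in $\CH^2$. But the $I$-line through $e_1$ is $J$-complex, and has curvature $-4$. The $I$-line through $e_1+e_2$ is spanned by $e_1+e_2$ and $Je_1-Je_2$, so it is totally real for $J$, and has curvature $-1$. This is a contradiction.
\end{proof}

\subsection{Completing the proofs}

\begin{proof}[Proof of Theorem \ref{thmA}]
Take $M$ from Proposition \ref{prop:M}. Its dimension $n+b$ can be any sufficiently large integer. Property (1) follows from that proposition and Lemma \ref{lem:smooth}. Suppose that $M'$ is closed, has a nonpositively curved $C^2$ metric, and satisfies $\pi_1(M')\cong\pi_1(M)$. Both manifolds are aspherical, so they are homotopy equivalent and have the same dimension. Since $\pi_1(M)$ contains $\Pi$, this contradicts Theorem \ref{thm:obstruct}.
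\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
The metrics of Lemma \ref{lem:smooth}, rescaled by a fixed constant, satisfy the stated bounds. The second assertion is part of Theorem \ref{thmA}. If $|\nabla\Rm|$ stayed bounded along a subsequence, the compactness theorem \cite[Chapter 11]{Pet} would give a limit in the $C^{2,\alpha}$ topology. This would be a nonpositively curved $C^2$ metric on $M$.
\end{proof}

\begin{rem}
We close with two comments on the construction.
\begin{itemize}
\item[(i)] The metric on $M$ is smooth outside a subset of codimension $2p$. It fails to be smooth only along the parts of $E'\times T$ and $E''\times T$ where $r\le3$.
\item[(ii)] The dimension of $M$ is very large, because of Lemma \ref{lem:orth} and the torus $T$. We have made no attempt to reduce it, and the argument says nothing about the Question in low dimensions.
\end{itemize}
\end{rem}

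\end{document}
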